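\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{{\bf Remark}}[section]

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\An}{\mathbb{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}

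\begin{document}

\title[Gumbel law for matrices with independent rows]{Gumbel law for the extreme eigenvalues of random Markov matrices and of matrices with independent rows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60B20, 15B51, 60G70, 52A23}
\keywords{extreme eigenvalues, random Markov matrices, log-concave distributions, Green function comparison, Gumbel law}

\begin{abstract}
Let $X=n^{-1/2}(\bx_1,\dots,\bx_n)^T$ be a real $n\times n$ matrix with independent rows. The vectors $\bx_i$ are assumed to be centered and almost isotropic, to have bounded moments in every direction, and to have lengths that concentrate at some polynomial rate. No independence or symmetry is required inside a row; for example, all isotropic log-concave distributions are allowed. We prove that the spectral radius of $X$ and the largest real part of its eigenvalues obey the Gumbel laws of the real Ginibre ensemble, and that the local eigenvalue statistics at the unit circle are universal. If $M$ is the Markov matrix obtained by normalizing the rows of an i.i.d. nonnegative array with finite moments, we deduce the Gumbel law for the second largest modulus of its eigenvalues. This settles a conjecture of Chafa\"{\i} on the spectral gap of a uniformly distributed Markov matrix.
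\end{abstract}
\maketitle

\section{Introduction}

Consider a Markov chain on $n$ states with transition matrix $M$, and order the eigenvalues of $M$ by decreasing modulus, starting from $\lambda_1(M)=1$. The rate at which the chain forgets its initial state is governed by $|\lambda_2(M)|$. It is natural to ask what this rate is for a typical chain with many states. The standard model is
\begin{equation}\label{eq:M}
M=(m_{ij})_{n,n},\qquad m_{ij}=\frac{\xi_{ij}}{\xi_{i1}+\cdots+\xi_{in}},
\end{equation}
where the $\xi_{ij}$ are i.i.d. nonnegative random variables, and $m_{ij}=1/n$ if the denominator vanishes. For exponential $\xi_{ij}$, the matrix $M$ is uniformly distributed on the polytope of all Markov matrices. In this case Chafa\"{\i} \cite{Ch} conjectured that $\sqrt n|\lambda_2(M)|\to1$ almost surely, and that $|\lambda_2(M)|$ has a limiting distribution after a deterministic centering and scaling. He left the form of the limit open. The circular law for $\sqrt nM$ was proved by Bordenave, Caputo and Chafa\"{\i} \cite{BCC}, but it does not describe the fluctuation of a single eigenvalue.

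The rows of $M$ are independent, while the normalization ties together the entries of each row. We will see that the particular form of this dependence is irrelevant. So we study the general model
\begin{equation}\label{eq:X}
X=\frac1{\sqrt n}(\bx_1,\dots,\bx_n)^T,\qquad \bx_i=(x_{i1},\dots,x_{in})^T\in\R^n,
\end{equation}
and its extreme eigenvalues
\[
\rho(X)=\max_j|\lambda_j(X)|,\qquad \rho'(X)=\max_j\Re\lambda_j(X).
\]
Our standing assumption is the following.

\medskip\noindent
{\bf Condition $\mathbf{C}_1$.} The vectors $\bx_1,\dots,\bx_n$ are independent. Their laws may depend on $i$ and $n$. There are constants $\kappa\in(0,1/4]$, $C_0$ and $C_p$, $p\ge1$, such that for all $i$ and $n$:
\begin{itemize}
\item[(a)] $\E\bx_i=0$, and $|\E x_{ij}x_{ik}-\mathbf 1_{\{j=k\}}|\le C_0/n$ for all $j,k$;
\item[(b)] $\E|v^T\bx_i|^p\le C_p$ for every unit vector $v\in\R^n$ and every $p\ge1$;
\item[(c)] $\E(\|\bx_i\|^2/n-1)^2\le C_0n^{-2\kappa}$.
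\end{itemize}

\begin{remark}
Throughout, $n$ is sufficiently large and $\ell=\log n$. The letters $c,C,C_p$ stand for positive constants that do not depend on $n$ and may change between occurrences. We write $\|\cdot\|$ for the Euclidean norm of a vector or of the array of entries of a tensor. For matrices, $\|\cdot\|_{op}$ and $\|\cdot\|_F$ are the operator and Frobenius norms.
\end{remark}

\begin{remark}\label{re:logconcave}
Every isotropic log-concave vector satisfies (a)--(c), for instance a uniform point of an isotropic convex body. Here (b) is Borell's lemma. Property (c) holds with $\kappa=1/6$ by the thin shell estimate $\PP(|\|\bx_i\|-\sqrt n|\ge t\sqrt n)\le C\exp(-c\sqrt n\min(t,t^3))$ of Gu\'edon and Milman \cite{GM}.
\end{remark}

The exactly solvable case of \eqref{eq:X} is the real Ginibre matrix, whose entries are i.i.d. $N(0,1/n)$. We denote it by $\Gamma$. Put
\[
\gamma_n=\log n-2\log\log n-\log2\pi,\qquad \gamma_n'=\frac{\log n-5\log\log n-\log(2\pi^4)}2,
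\]
and let $\mathcal G$ be the Gumbel law with distribution function $\exp(-\frac12e^{-t})$. The first limit below is due to Rider and Sinclair \cite{RS}. For the second, see Akemann and Phillips \cite{AP} and Cipolloni, Erd\H os, Schr\"oder and Xu \cite{CESX1}.

\begin{theorem}[Gaussian case]\label{th:gauss}
As $n\to\infty$,
\[
\sqrt{4n\gamma_n}\,(\rho(\Gamma)-1)-\gamma_n\stackrel d\longrightarrow\mathcal G,\qquad
\sqrt{4n\gamma_n'}\,(\rho'(\Gamma)-1)-\gamma_n'\stackrel d\longrightarrow\mathcal G.
\]
\end{theorem}

For i.i.d. entries, the universality of the local statistics at the unit circle was proved by Cipolloni, Erd\H os and Schr\"oder \cite{CES1}. The work closest to ours is that of Cipolloni, Erd\H os and Xu \cite{CEX}, who proved the Gumbel law for complex i.i.d. entries. For dependent entries within a row, Adamczak \cite{Ad} obtained the circular law in the log-concave case, and Heiny and Louvaris \cite{HL} showed that the spectral radius tends to $1$ for self-normalized rows with symmetric entries. These two results are of first order. Fluctuations are known for the Hermitian matrix $X^TX$. Bao and Xu \cite{BX} proved the Tracy--Widom law for unconditional log-concave rows. Under optimal concentration of all quadratic forms of a row, local laws are given in \cite{FMPW} and the Tracy--Widom law in \cite{CL}. Note that (c) concerns only one quadratic form, and allows any polynomial rate.

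Our aim is to extend Theorem \ref{th:gauss} to all matrices obeying $\mathbf C_1$. The main results are as follows.

\begin{theorem}\label{th:main}
Let $X$ satisfy $\mathbf C_1$. Then, as $n\to\infty$,
\[
\sqrt{4n\gamma_n}\,(\rho(X)-1)-\gamma_n\stackrel d\longrightarrow\mathcal G,\qquad
\sqrt{4n\gamma_n'}\,(\rho'(X)-1)-\gamma_n'\stackrel d\longrightarrow\mathcal G.
\]
\end{theorem}

\begin{theorem}\label{th:local}
Let $X$ satisfy $\mathbf C_1$, and let $z_0=z_0(n)$ lie on the unit circle. For every continuous $f:\CC\to\R$ with compact support,
\[
\E\exp\Big(\ii\sum_jf\big(\sqrt n(\lambda_j(X)-z_0)\big)\Big)-\E\exp\Big(\ii\sum_jf\big(\sqrt n(\lambda_j(\Gamma)-z_0)\big)\Big)\longrightarrow0.
\]
\end{theorem}

Thus the rescaled eigenvalue process at an edge point, real or not, has the same limit as for $\Gamma$; these limits are computed in \cite{BS}. By Remark \ref{re:logconcave}, both theorems hold for arbitrary isotropic log-concave rows. For Markov matrices we obtain the following.

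\begin{theorem}\label{th:markov}
Let $M$ be given by \eqref{eq:M}, where $\xi_{11}\ge0$ has a fixed law with mean $\mu$, variance $\sigma^2>0$ and finite moments of all orders. Then, as $n\to\infty$,
\begin{gather*}
\sqrt{4n\gamma_n}\Big(\frac{\mu\sqrt n}\sigma|\lambda_2(M)|-1\Big)-\gamma_n\stackrel d\longrightarrow\mathcal G,\\
\sqrt{4n\gamma_n'}\Big(\frac{\mu\sqrt n}\sigma\max_{j\ge2}\Re\lambda_j(M)-1\Big)-\gamma_n'\stackrel d\longrightarrow\mathcal G.
\end{gather*}
\end{theorem}

\begin{remark}
The exponential case, where $\mu=\sigma$, proves the distributional part of Chafa\"{\i}'s conjecture and identifies the limit. The almost sure part is a short consequence of known results, see Remark \ref{re:as}. The second limit describes the spectral gap of the continuous time chain with generator $M-I$. We do not claim that the moment assumptions or the polynomial rate in (c) are optimal.
\end{remark}

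\begin{definition}[\cite{TV}]
An event holds with \emph{overwhelming probability} if its complement has probability $O(n^{-D})$ for every fixed $D$, uniformly in all the parameters on which the event depends.
\end{definition}

Our starting point is the idea by which Bao, Pan and Zhou \cite{BPZ} treated sample correlation matrices; see also Pillai and Yin \cite{PY1,PY2}. In the Green function comparison of Erd\H os, Yau and Yin \cite{EYY}, one replaces a whole row at a time, so the dependence inside a row never has to be undone. Delocalization of the singular vectors then makes the mismatch of higher moments harmless. We apply this to the singular values of $X-z$ on the scale $\eta\approx n^{-3/4}$. As was found in \cite{CES1}, every order of the expansion gains a factor $1/(n\eta)\approx n^{-1/4}$ on this scale.

Two further ideas are needed. First, we do not use Girko's formula. The number of eigenvalues enclosed by a contour is locally constant as long as $X-z$ is invertible along the contour. After multiplication by a cutoff which keeps the singular values away from zero there, any function of this number becomes a smooth function of $X$, and only the cutoff is ever differentiated. Second, for a general row it is not enough that the singular vectors have small coordinates. What we need is that the first four moments of the row look Gaussian in their directions. We express this through a family of tensors which is closed under differentiation, and we put these tensors into the cutoff too. As a result, all a priori estimates have to be proved for $\Gamma$ only, and no local law for $X$ is used. Carrying a regularity cutoff through a replacement argument goes back to Tao and Vu \cite{TV}. Smoothed maxima were used for extremal spectral statistics in \cite{LLM}, and a cutoff on the least singular value appears, inside Girko's formula, in \cite{CEX}.

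The paper is arranged as follows. Section 2 collects the basic tools. Section 3 contains the two technical results on the Ginibre matrix: a resolvent bound along a contour, and delocalization with respect to the laws of the rows. The Green function comparison theorem is proved in Section 4, and Theorems \ref{th:main}--\ref{th:markov} are derived from it in Section 5. Two lemmas of Section 3 are proved in the appendices.

\section{Basic Tools}

Let $Y$ be a real $n\times n$ matrix, $z\in\CC$, $Y_z=Y-z$ and $\eta>0$. We work with the Green function
\[
G(z,\eta)=\begin{pmatrix}-\ii\eta&Y_z\\Y_z^*&-\ii\eta\end{pmatrix}^{-1}
=\begin{pmatrix}\ii\eta(Y_zY_z^*+\eta^2)^{-1}&Y_z(Y_z^*Y_z+\eta^2)^{-1}\\(Y_z^*Y_z+\eta^2)^{-1}Y_z^*&\ii\eta(Y_z^*Y_z+\eta^2)^{-1}\end{pmatrix}.
\]
With $e_1,\dots,e_n$ the standard basis, we normalize its blocks as
\begin{gather*}
P(z)=\eta^2(Y_z^*Y_z+\eta^2)^{-1},\qquad d_{jk}(z)=n\eta^2\big((Y_zY_z^*+\eta^2)^{-1}\big)_{jk},\\
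b_k(z)=\sqrt n\,\eta\,(Y_z^*Y_z+\eta^2)^{-1}Y_z^*e_k.
\end{gather*}
One may think of $P$ as a smoothed projection onto the right singular vectors of $Y_z$ with singular value below $\eta$. If $\sigma_1\le\dots\le\sigma_n$ are the singular values of $Y_z$, then
\begin{equation}\label{eq:basic}
\begin{gathered}
0\le P\le I,\qquad |d_{jk}|^2\le d_{jj}d_{kk},\qquad \|b_k\|^2\le d_{kk},\\
\Tr P=\frac1n\sum_kd_{kk}=\sum_j\frac{\eta^2}{\sigma_j^2+\eta^2}.
\end{gathered}
\end{equation}
Both $P_{kk}$ and $d_{kk}$ are positive and increasing in $\eta$. Since $Y$ is real, replacing $z$ by $\bar z$ conjugates the entries of $P$, $b_k$ and $(d_{jk})$.

The first lemma describes the effect of changing one row.

\begin{lemma}\label{le:deriv}
Fix $1\le i\le n$ and $\bx\in\R^n$. Let $\partial$ be the derivative with respect to $Y$ in the direction $n^{-1/2}e_i\bx^T$, and put $\psi=1/(n\eta)$. Then
\begin{align}
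\partial P&=-\psi\big(b_i\bx^TP+P\bx\, b_i^*\big),\label{eq:dP}\\
\partial b_k&=-\psi\big((\bx^Tb_k)\,b_i-d_{ik}P\bx\big),\label{eq:db}\\
\partial d_{jk}&=-\psi\big(d_{ji}\,\bx^Tb_k+d_{ik}\,\bx^T\bar b_j\big).\label{eq:dd}
\end{align}
\end{lemma}

\begin{proof}
The three formulas are the blocks $(2,2)$, $(2,1)$ and $(1,1)$ of
\[
\partial G=-\frac1{\sqrt n}\,G\begin{pmatrix}0&e_i\bx^T\\\bx e_i^T&0\end{pmatrix}G.\qedhere
\]
\end{proof}

The remaining tools are quoted from the literature. For a constant $A\ge1$, set
\begin{gather*}
\delta=\delta(z)=|z|^2-1,\qquad \An=\{z:\ -A\le\sqrt n\,\delta(z)\le A\sqrt\ell\},\\
\Theta(z)=e^{-n\delta(z)^2/2}+\mathbf 1_{\{|\Im z|\le\ell/\sqrt n\}}.
\end{gather*}
Constants may depend on $A$. We will use the standard fact that $\|\Gamma\|_{op}\le3$ with overwhelming probability.

\begin{lemma}[Local law, \cite{AEK}]\label{le:local}
Fix $0<\zeta<1/10$, and let $\eta_0=n^{-3/4+\zeta}$ and $Y=\Gamma$. For each $z\in\An$, with overwhelming probability,
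\[
\max_a|G_{aa}(z,\eta_0)|\le n^{-1/4+\zeta},\qquad\max_{a,b}|G_{ab}(z,\eta_0)|\le3.
\]
\end{lemma}

This is a weak form of Theorem 5.2 of \cite{AEK}; see also \cite{CES1}. That theorem approximates the entries of $G$ by those of a deterministic matrix, with error $\sqrt{|m|/(n\eta_0)}+1/(n\eta_0)$ up to an arbitrarily small power of $n$. The deterministic matrix has diagonal entries $m=O(\eta_0^{1/3}+|\delta|^{1/2})$, and its other entries have modulus at most $|z|$.

\begin{lemma}[\cite{Ed,EKS}]\label{le:density}
The intensity of the real eigenvalues of $\Gamma$ is at most $C\sqrt n$ on $\R$. The intensity of the nonreal eigenvalues is at most
\[
\frac n\pi e^{-n|z|^2}\sum_{k=0}^{n-2}\frac{(n|z|^2)^k}{k!},
\]
and hence at most $Cne^{-n\delta^2/2}$ on $\An$.
\end{lemma}

The displayed bound is Edelman's formula combined with $\operatorname{erfc}(t)\le e^{-t^2}/(t\sqrt\pi)$. The last assertion is Chernoff's bound for the Poisson law when $\delta\ge0$, and is trivial when $-A/\sqrt n\le\delta<0$.

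\begin{lemma}[Concentration on the rotation group, {\cite[Chapter 5]{Me}}]\label{le:SO}
Let $O$ be Haar distributed on $SO(m)$, and let $f$ be $L$-Lipschitz for the Frobenius norm. Then $\|f(O)-\E f(O)\|_{L^p}\le C_pL/\sqrt m$ for every $p\ge1$.
\end{lemma}

\begin{lemma}[Kac--Rice formula, {\cite[Theorem 6.2]{AW}}]\label{le:KR}
Let $\mathcal X$ be an $\R^d$-valued Gaussian field with $C^1$ paths on an open subset of $\R^d$, such that each $\mathcal X(t)$ has a density $p_t$. Let $v\in\R^d$, and suppose that almost surely there is no $t$ with $\mathcal X(t)=v$ and $\det\mathcal X'(t)=0$. Then for every Borel subset $B$ of the domain,
\[
\E\,\#\{t\in B:\mathcal X(t)=v\}=\int_B\E\big[\,|\det\mathcal X'(t)|\ \big|\ \mathcal X(t)=v\big]\,p_t(v)\,dt.
\]
\end{lemma}

\section{Main Technical Results}

The results of this section concern the Ginibre matrix along a contour. We first specify which contours are allowed.

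\begin{definition}
A nonempty compact set $\cC=\cC(n)\subset\CC$ is \emph{admissible} if there is a constant $A$ with the following property. For all $0<w\le1/(\ell\sqrt n)$, the closed $w$-neighborhood $\cC_w$ of $\cC$ lies in $\An$, and
\begin{equation}\label{eq:adm}
n\int_{\cC_w}\Theta(z)\,d^2z+\sqrt n\,|\cC_w\cap\R|\le\ell^A\sqrt n\,w.
\end{equation}
Here $|\cdot|$ is the Lebesgue measure on $\R$.
\end{definition}

In Sections 3 and 4 we fix an admissible $\cC$ and the parameters
\begin{equation}\label{eq:par}
\epsilon=\frac\kappa{100},\quad K=n^\epsilon,\quad\eta=n^{-3/4-\epsilon},\quad\psi=\frac1{n\eta}=n^{-1/4+\epsilon},\quad\tau_s=n^{-1+s/4-\kappa/2}.
\end{equation}
We choose an $n^{-1}$-net of $\cC$ consisting of $O(n^2)$ points of $\cC$, and let $\cZ$ be the union of this net and its complex conjugate.

\begin{theorem}[Resolvent bound along the contour]\label{th:contour}
We have
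\[
\PP\Big(\sup_{z\in\cC}\|(\Gamma-z)^{-1}\|_{op}\ge n^{3/4+\epsilon/2}\Big)\le\ell^Cn^{-\epsilon/4}.
\]
\end{theorem}

The second result needs more notation. Given $Y$, consider the following functions of $\by\in\R^n$, where $1\le k\le n$ and $z\in\cZ$:
\begin{equation}\label{eq:features}
\by^Tb_k(z)\in\CC,\qquad P(z)^{1/2}\by\in\CC^n,\qquad\by^TP(z)\by\in\R.
\end{equation}
Their degrees are $1$, $1$ and $2$. A \emph{monomial} $\fm(\by)$ is a tensor product of such functions, in which $k$ and $z$ may vary from factor to factor. Its degree is the sum of the degrees of the factors. A monomial is labeled by the types, indices and points of its factors, and there are $O(n^{3s})$ labels of degree $s$. For a signed measure $\nu$ on $\R^n$ with finite moments, define
\[
\nu(\fm)=\int\fm(\by)\,\nu(d\by),\qquad[\nu]_s=\max_{\deg\fm=s}\|\nu(\fm)\|.
\]
These quantities are functions of $Y$. Finally, let
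\[
\nu_i=(\text{law of }\bx_i)-N(0,I_n),\qquad1\le i\le n.
\]
Thus $[\nu_i]_s$ measures how far the $s$-th moments of $\bx_i$ are from the Gaussian ones in the directions selected by $P$ and the $b_k$.

\begin{theorem}[Delocalization with respect to the rows]\label{th:deloc}
Assume $\mathbf C_1$. With probability at least $1-n^{-\epsilon/5}$, the matrix $Y=\Gamma$ satisfies
\[
\Tr P(z)\le\frac14,\qquad d_{kk}(z)\le\frac K2,\qquad[\nu_i]_s\le\frac{\tau_s}2
\]
for all $z\in\cZ$, $1\le i,k\le n$ and $s=2,3,4$.
\end{theorem}

The proof of Theorem \ref{th:contour} starts from an estimate at a single point.

\begin{lemma}\label{le:tail}
For all $z\in\An\setminus\R$ and $H\ge\ell$,
\[
\PP\big(\|(\Gamma-z)^{-1}\|_{op}\ge Hn^{3/4}\big)\le\ell^CH^{-1}\Theta(z)+n^{-10}.
\]
\end{lemma}

\begin{remark}
The scale $n^{3/4}$ was identified in \cite{CES2}. For the complex Ginibre matrix, a bound containing the essential factor $e^{-n\delta^2/2}$ is Proposition 2.7 of \cite{CESX2}. We need the real case, and give a direct proof in Appendix A.
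\end{remark}

\begin{proof}[Proof of Theorem \ref{th:contour}]
Put $w=n^{-1/2-\epsilon/4}$ and $L=e^{-1}n^{3/4+\epsilon/2}$. Let $\mathcal E$ be the event that $\|\Gamma\|_{op}\le3$ and that $\Gamma$ has no eigenvalue in $\cC_{2w}$. By Lemma \ref{le:density} and \eqref{eq:adm}, we have $\PP(\mathcal E^c)\le\ell^Cn^{-\epsilon/4}$.

On $\mathcal E$ the resolvent is holomorphic near $\cC_w$. Hence
\[
\varphi(z)=\log^+\big(\|(\Gamma-z)^{-1}\|_{op}/L\big)
\]
is subharmonic there, and
\begin{equation}\label{eq:submean}
\sup_{z\in\cC}\varphi(z)\le\frac1{\pi w^2}\int_{\cC_w}\varphi(z)\,d^2z.
\end{equation}
On $\mathcal E$ we also have, for $z\in\cC_w$,
\[
\|(\Gamma-z)^{-1}\|_{op}\le\frac{\|\Gamma-z\|_{op}^{n-1}}{|\det(\Gamma-z)|}\le(5/w)^n,
\]
so $\varphi(z)\le n^2$. For nonreal $z\in\cC_w$, Lemma \ref{le:tail} therefore gives
\[
\E\varphi(z)\mathbf 1_{\mathcal E}\le\int_0^{n^2}\PP\big(\|(\Gamma-z)^{-1}\|_{op}\ge Le^t\big)dt\le\ell^Cn^{-\epsilon/2}\Theta(z)+n^{-8}.
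\]
Inserting this into \eqref{eq:submean} and using \eqref{eq:adm}, we find
\[
\E\Big[\mathbf 1_{\mathcal E}\sup_\cC\varphi\Big]\le\frac{\ell^Cn^{-\epsilon/2}}{\sqrt n\,w}+n^{-6}\le\ell^Cn^{-\epsilon/4}.
\]
The event in the theorem is $\{\sup_\cC\varphi\ge1\}$, so Markov's inequality finishes the proof.
\end{proof}

For Theorem \ref{th:deloc} we use the principle of Sudakov \cite{Su} and Diaconis and Freedman \cite{DF} that most marginals of a thin shell distribution are nearly Gaussian. The version we need keeps a few coordinates fixed. Let $J\subset\{1,\dots,n\}$ have four elements. Let $O$ be Haar distributed on the group of rotations that fix $e_j$ for all $j\in J$, which is a copy of $SO(n-4)$. For $v\in\CC^n$ put
\[
\|v\|_J^2=\|v\|^2+\sqrt n\sum_{j\in J}|e_j^Tv|^2.
\]

\begin{lemma}\label{le:rot}
Assume $\mathbf C_1$. For $s\in\{2,3,4\}$, $v_1,\dots,v_s\in\CC^n$, $1\le i\le n$ and $p\ge2$,
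\[
\Big\|\int\prod_{a=1}^s(\by^TOv_a)\,\nu_i(d\by)\Big\|_{L^p}\le C_p\,n^{-1+s/4-\kappa}\prod_{a=1}^s\|v_a\|_J.
\]
\end{lemma}

The proof is deferred to Appendix B.

\begin{proof}[Proof of Theorem \ref{th:deloc}]
Apply Lemma \ref{le:local} with $\zeta=\epsilon/4$ at all points of $\cZ$. By monotonicity, with overwhelming probability,
\begin{equation}\label{eq:diag}
d_{kk}(z)\le K^{1/2},\qquad nP_{kk}(z)\le K^{1/2}\qquad(1\le k\le n,\ z\in\cZ),
\end{equation}
and this remains true if $\eta$ is replaced by any $\eta'\in(0,\eta_0]$. In other words, the diagonal entries of $GG^*=G^*G$ at $\eta'$ are at most $K^{1/2}/(n\eta'^2)$. By the Cauchy--Schwarz inequality, the same bound holds for $|\partial_{\eta'}G_{ab}|=|(G^2)_{ab}|$. Integrating from $\eta$ to $\eta_0$ gives $|G_{ab}(z,\eta)|\le3+K^{1/2}\psi\le4$. Consequently,
\begin{equation}\label{eq:bentry}
|e_j^Tb_k(z)|\le4\sqrt n\,\eta\le4n^{-1/4}\qquad(1\le j,k\le n,\ z\in\cZ).
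\end{equation}

The second assertion of the theorem follows from \eqref{eq:diag}. For the first, let $\eta_1=n^{-3/4-\epsilon/2}$. By Theorem \ref{th:contour}, outside an event of probability $\ell^Cn^{-\epsilon/4}$, all singular values of $\Gamma-z$ exceed $\eta_1$ for all $z\in\cZ$. Then \eqref{eq:basic} and \eqref{eq:diag} at $\eta'=\eta_1$ yield
\[
\Tr P(z)\le\sum_j\frac{\eta^2}{\sigma_j^2}\le\frac{2\eta^2}{\eta_1^2}\sum_j\frac{\eta_1^2}{\sigma_j^2+\eta_1^2}\le2K^{-1/2}\le\frac14.
\]

For the third assertion, fix $i$ and a monomial $\fm$ of degree $s$. Choose $J$ containing the indices $k$ of all the vectors $b_k$ in $\fm$, and take $O$ as above, independent of $\Gamma$. The matrix $O\Gamma O^T$ has the same law as $\Gamma$. This conjugation sends $P$ to $OPO^T$, and it sends $b_k$ to $Ob_k$ for $k\in J$. Therefore
\[
\|\nu_i(\fm)\|\stackrel d=\|T\|,\qquad T=\int\fm(O^T\by)\,\nu_i(d\by).
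\]
Let $v_\alpha(z)^T$, $1\le\alpha\le n$, be the rows of $P(z)^{1/2}$. At the point $O^T\by$, the three functions in \eqref{eq:features} equal
\[
\by^TOb_k,\qquad(\by^TOv_\alpha)_{\alpha},\qquad\sum_\alpha(\by^TOv_\alpha)(\by^TO\bar v_\alpha).
\]
Condition on a matrix $\Gamma$ for which \eqref{eq:diag} and \eqref{eq:bentry} hold. Then
\[
\|b_k\|_J^2\le K^{1/2}+64\le K,\qquad\sum_\alpha\|v_\alpha\|_J^2=\Tr P+\sqrt n\sum_{j\in J}P_{jj}\le K.
\]
Each entry of $T$ is a sum of integrals of the form in Lemma \ref{le:rot}, the sum running over the indices $\alpha$ of the quadratic factors. We bound the $L^p$ norm of each entry by the triangle inequality. For $p\ge2$, the squared $L^p$ norm of $\|T\|$ is at most the sum of the squared $L^p$ norms of the entries. Thus
\[
\big(\E_O\|T\|^p\big)^{1/p}\le C_pK^{s/2}n^{-1+s/4-\kappa}\le C_pn^{-\kappa/4}\tau_s.
\]
As $p$ is arbitrary, $\|\nu_i(\fm)\|\le\tau_s/2$ with overwhelming probability. A union bound over the polynomially many pairs $(i,\fm)$ completes the proof.
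\end{proof}

\section{Green function comparison theorem}

Let $\cU$ be the open set of real $n\times n$ matrices with no eigenvalue on $\cC$. Eigenvalues depend continuously on the matrix. So if $\Omega$ is a region whose boundary lies in $\cC$, the number of eigenvalues in $\Omega$ is locally constant on $\cU$. The next theorem compares all statistics of this kind at once.

\begin{theorem}[Green function comparison theorem along a contour]\label{th:GFT}
Let $X$ satisfy $\mathbf C_1$ and let $\cC$ be admissible. Let $F$ be a measurable complex function of a real $n\times n$ matrix, such that $|F|\le1$ and $F$ is locally constant on $\cU$. Then
\[
|\E F(X)-\E F(\Gamma)|\le Cn^{-\kappa/500},
\]
where $C$ does not depend on $F$.
\end{theorem}

We begin by constructing the cutoff. Let $(q_\alpha)_{\alpha\in\mathcal I}$ be the family of the nonnegative functions of $Y$
\begin{equation}\label{eq:obs}
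2\Tr P(z)=\frac2n\sum_{k}d_{kk}(z),\qquad\frac{d_{kk}(z)}K,\qquad\frac{\|\nu_j(\fm)\|^2}{\tau_s^2},
\end{equation}
where $z\in\cZ$, $1\le j,k\le n$, and $\fm$ is a monomial of degree $s\in\{2,3,4\}$. We have $|\mathcal I|\le n^{14}$. The square roots in $\fm$ disappear from the squared norm, so every $q_\alpha$ is smooth. Put
\[
N=\lceil\ell^2\rceil,\qquad Q=\sum_{\alpha\in\mathcal I}q_\alpha^N,\qquad\cS=\{Y:\ Q(Y)\le1\}.
\]
On the closed set $\cS$ all the $q_\alpha$ are at most $1$, that is,
\begin{equation}\label{eq:onS}
\Tr P(z)\le\frac12,\qquad|d_{jk}(z)|\le K,\qquad[\nu_j]_s\le\tau_s\quad(s=2,3,4).
\end{equation}
By \eqref{eq:basic}, the first bound forces the least singular value of $Y-z$ to be at least $\eta>n^{-1}$ for $z\in\cZ$. Hence $\cS\subset\cU$.

Fix a smooth $\chi:\R\to[0,1]$ which equals $1$ on $(-\infty,1/2]$ and $0$ on $[1,\infty)$, and set
\[
\Phi(Y)=F(Y)\chi(Q(Y)).
\]
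The function $F$ is constant near each point of $\cS$, and $\Phi$ vanishes off $\cS$. So $\Phi$ is smooth on the space of all real matrices, and its derivatives are $F$ times those of $\chi(Q)$.

The proof of Theorem \ref{th:GFT} rests on two deterministic lemmas. In both, the row index $i$ is fixed and $\partial$ is the derivative of Lemma \ref{le:deriv}. Note that $\partial^s\Phi(Y)$ is a homogeneous polynomial of degree $s$ in $\bx$.

\begin{lemma}\label{le:Phi}
Let $1\le s\le5$, and let $\nu$ be a signed measure on $\R^n$ with finite moments. For every $Y$,
\[
\Big|\int\partial^s\Phi(Y)\,\nu(d\bx)\Big|\le C(N\psi K^2)^s\,[\nu]_s\,\mathbf 1_{\{Y\in\cS\}}.
\]
\end{lemma}

Taking for $\nu$ the unit mass at $\bx$, we get in particular
\begin{equation}\label{eq:fifth}
|\partial^5\Phi(Y)|\le C(N\psi K^2)^5\,\Xi(Y,\bx)^5\,\mathbf 1_{\{Y\in\cS\}},
\end{equation}
where
\[
\Xi(Y,\bx)=\max_{k\le n,\ z\in\cZ}\max\big\{|\bx^Tb_k(z)|,\ (\bx^TP(z)\bx)^{1/2}\big\}.
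\]
In a Taylor remainder, $Y$ itself depends on $\bx$. The second lemma deals with this dependence.

\begin{lemma}\label{le:stab}
Let $Y_\theta=Y_0+\theta n^{-1/2}e_i\bx^T$. Suppose that at $Y_0$,
\begin{equation}\label{eq:typical}
|\bx^Tb_k(z)|^2\le Kd_{kk}(z),\qquad\bx^TP(z)\bx\le K\Tr P(z)\qquad(1\le k\le n,\ z\in\cZ).
\end{equation}
If $\theta_*\in[0,1]$ and $Y_{\theta_*}\in\cS$, then $\Xi(Y_{\theta_*},\bx)\le3K$.
\end{lemma}

We first prove the theorem assuming the two lemmas.

\begin{proof}[Proof of Theorem \ref{th:GFT}]
Take $\Gamma=n^{-1/2}(\bg_1,\dots,\bg_n)^T$ independent of $X$. Let $X_i$ have the first $i$ rows of $X$ and the last $n-i$ rows of $\Gamma$, so that $X_0=\Gamma$ and $X_n=X$. Fix $i$, and let $Y_0$ be $X_i$ with its $i$-th row set to zero. Then $Y_0$ is independent of $(\bx_i,\bg_i)$. The matrices $X_i$ and $X_{i-1}$ are the matrices $Y_1$ of Lemma \ref{le:stab} for $\bx=\bx_i$ and $\bx=\bg_i$, respectively. By Taylor's formula,
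\[
\Phi(Y_1)=\sum_{s=0}^4\frac1{s!}\partial^s\Phi(Y_0)+R(\bx),\qquad|R(\bx)|\le\sup_{0\le\theta\le1}|\partial^5\Phi(Y_\theta)|.
\]

We condition on $Y_0$ and compare the expectations for the two choices of $\bx$. The terms with $s=0$ agree, and those with $s=1$ have mean zero. For $s=2,3,4$, Lemma \ref{le:Phi}, \eqref{eq:onS} and \eqref{eq:par} bound the difference by
\[
\Big|\int\partial^s\Phi(Y_0)\,\nu_i(d\bx)\Big|\le C(N\psi K^2)^s\tau_s\le CN^4n^{-1-\kappa/2+12\epsilon}\le n^{-1-\kappa/4}.
\]

For the remainder, note that both $\bx_i$ and $\bg_i$ satisfy (b). By \eqref{eq:basic} and the spectral decomposition of $P$, at $Y_0$ we have
\[
\|\bx^Tb_k\|_{L^p}\le C_p\,d_{kk}^{1/2},\qquad\|\bx^TP\bx\|_{L^p}\le C_p\Tr P.
\]
So \eqref{eq:typical} holds with overwhelming conditional probability, whatever $Y_0$ is. When it holds, we use Lemma \ref{le:stab} in \eqref{eq:fifth}. When it fails, we use the bound $\Xi(Y,\bx)\le K^{1/2}\|\bx\|$, valid on $\cS$, together with $\E\|\bx\|^{10}\le Cn^5$ and the Cauchy--Schwarz inequality. This gives
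\[
\E|R(\bx)|\le C(N\psi K^3)^5=CN^5n^{-5/4+20\epsilon}\le n^{-1-\kappa/4}.
\]
Summing over $i$, we obtain
\begin{equation}\label{eq:Phicomp}
|\E\Phi(X)-\E\Phi(\Gamma)|\le Cn^{-\kappa/4}.
\end{equation}

It remains to remove the cutoff. On the event of Theorem \ref{th:deloc}, all the $q_\alpha(\Gamma)$ are at most $1/2$, so $Q(\Gamma)\le n^{14}2^{-N}\le1/2$. Hence $\E[1-\chi(Q(\Gamma))]\le n^{-\epsilon/5}$. By \eqref{eq:Phicomp} with $F\equiv1$, also $\E[1-\chi(Q(X))]\le Cn^{-\epsilon/5}$. Since $|F-\Phi|\le1-\chi(Q)$, the theorem follows from \eqref{eq:Phicomp}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:Phi}]
We may assume $Y\in\cS$. Given vector variables $\by_1,\dots,\by_r\in\R^n$, a \emph{letter} is one of the scalars
\[
d_{jk}(z),\qquad\by_a^Tb_k(z),\qquad\by_a^TP(z)\by_{a'}\qquad(z\in\cZ),
\]
where $a=a'$ is allowed. Those of the first kind are called $d$-letters. A \emph{word} is a product of letters.

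\emph{Step 1: integrals of words.} Let $W$ be a word with $h$ $d$-letters and with degree $s_a\ge1$ in $\by_a$. We claim that for any signed measures $\mu_1,\dots,\mu_r$ with finite moments,
\begin{equation}\label{eq:word}
\Big|\int W\,\mu_1(d\by_1)\cdots\mu_r(d\by_r)\Big|\le K^h\prod_{a=1}^r[\mu_a]_{s_a}.
\end{equation}
The $d$-letters are bounded by \eqref{eq:onS}. Each letter that involves two different variables is split as
\[
\by_a^TP(z)\by_{a'}=\sum_{t=1}^n\big(P(\bar z)^{1/2}\by_a\big)_t\big(P(z)^{1/2}\by_{a'}\big)_t.
\]
The factors depending on $\by_a$ now form an entry of a monomial $\fm_a$ of degree $s_a$. Apart from the $d$-letters, the integral is therefore a complete contraction of the tensors $\mu_a(\fm_a)$, in which each summation index is shared by two different tensors. If two tensors are contracted over all their common indices, the norm of the result is at most the product of their norms, by the Cauchy--Schwarz inequality. Each remaining index is again shared by two different tensors. Repeating this $r-1$ times proves \eqref{eq:word}.

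\emph{Step 2: derivatives of the $q_\alpha$.} The first two functions in \eqref{eq:obs} are linear combinations of single $d$-letters, with coefficients of total absolute value at most $2$. For the third, with $\deg\fm=s'$, we have
\[
q_\alpha=\tau_{s'}^{-2}\iint\langle\fm(\by),\fm(\by')\rangle\,\nu_j(d\by)\nu_j(d\by').
\]
The Hermitian inner product under the integral is a word without $d$-letters, of degree $s'$ in each of $\by$ and $\by'$.

Now regard $\bx$ as one more variable, and recall that $\overline{b_k(z)}=b_k(\bar z)$. By \eqref{eq:dP}--\eqref{eq:dd}, the derivative of any letter is $\psi$ times a signed sum of two words of two letters each. In each of these words the degree in $\bx$ has increased by one, the degrees in the other variables are unchanged, and the number of $d$-letters has increased by at most one.

Consider a product $\prod_{a=1}^r\partial^{s_a}q_{\alpha_a}$ with $s_a\ge1$ and $\sum_as_a=s$. Give each factor of the third type its own pair of auxiliary variables. The product is then $\psi^s$ times a linear combination of integrated words, which have degree $s$ in $\bx$ and at most $r+s\le2s$ $d$-letters. Apart from the factors $\tau_{s'}^{-2}$, the coefficients have total absolute value at most $C$. We integrate $\bx$ against $\nu$ and apply \eqref{eq:word}. Each auxiliary pair contributes $[\nu_j]_{s'}^2\le\tau_{s'}^2$, which cancels its factor $\tau_{s'}^{-2}$. Thus
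\begin{equation}\label{eq:prodq}
\Big|\int\prod_{a=1}^r\partial^{s_a}q_{\alpha_a}\,\nu(d\bx)\Big|\le C(\psi K^2)^s[\nu]_s.
\end{equation}

\emph{Step 3: the chain rule.} With $\pi$ running over the set partitions of $\{1,\dots,s\}$ and of $\{1,\dots,t\}$, respectively,
\begin{gather*}
\partial^s\chi(Q)=\sum_\pi\chi^{(|\pi|)}(Q)\prod_{B\in\pi}\partial^{|B|}Q,\\
\partial^tQ=\sum_{\alpha\in\mathcal I}\sum_\pi\frac{N!}{(N-|\pi|)!}\,q_\alpha^{N-|\pi|}\prod_{B\in\pi}\partial^{|B|}q_\alpha.
\end{gather*}
For $j\le5$, H\"older's inequality gives $\sum_\alpha q_\alpha^{N-j}\le Q^{1-j/N}|\mathcal I|^{j/N}\le2$. Hence $\partial^s\Phi$ is a linear combination of the products in \eqref{eq:prodq}, with coefficients that do not depend on $\bx$ and have total absolute value at most $CN^s$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:stab}]
Fix $z\in\cZ$. We regard $a=\bx^TP\bx$, $\beta_k=\bx^Tb_k$ and $d_{jk}$ as functions of $\theta\in[0,1]$. By Lemma \ref{le:deriv},
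\begin{equation}\label{eq:ode}
a'=-2\psi a\,\Re\beta_i,\qquad\beta_k'=-\psi(\beta_i\beta_k-d_{ik}a),\qquad d_{kk}'=-2\psi\,\Re(d_{ki}\beta_k).
\end{equation}
We will use repeatedly that $\psi K\to0$.

A perturbation of rank one changes the counting function of the singular values by at most $1$. By \eqref{eq:basic}, it changes $\Tr P$ by at most $1$. So $\Tr P\le2$ at $\theta=0$, and $a(0)\le2K$. From \eqref{eq:ode} with $k=i$ we get $(|\beta_i|^2/d_{ii})'=2\psi a\,\Re\beta_i=-a'$. Therefore $a+|\beta_i|^2/d_{ii}$ is constant, and \eqref{eq:typical} gives
\[
a+\frac{|\beta_i|^2}{d_{ii}}\le3K\qquad\text{on }[0,1].
\]
It follows that $|(d_{ii}^{-1/2})'|\le\psi|\beta_i|d_{ii}^{-1/2}\le\psi\sqrt{3K}$. Since $d_{ii}(\theta_*)\le K$, we conclude that
\[
d_{ii}\le2K,\qquad|\beta_i|\le\sqrt6K,\qquad a\le3K\qquad\text{on }[0,1].
\]

For an arbitrary $k$, put $u=Kd_{kk}+|\beta_k|^2$. Then $|d_{ik}|^2\le2Kd_{kk}\le2u$, and \eqref{eq:ode} shows that
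\[
|d_{kk}'|\le C\psi u,\qquad|\beta_k'|\le C\psi K\sqrt u,\qquad|u'|\le C\psi Ku.
\]
By Gronwall's inequality and \eqref{eq:typical}, $u\le2u(0)\le4Kd_{kk}(0)$ on $[0,1]$. Consequently $|d_{kk}(\theta_*)-d_{kk}(0)|\le C\psi Kd_{kk}(0)$, which implies $d_{kk}(0)\le2d_{kk}(\theta_*)\le2K$. Thus $|\beta_k|^2\le u\le8K^2$. Together with $a\le3K$, this proves the lemma.
\end{proof}

\section{Proofs of main theorems}

To derive the main results, we only have to choose suitable contours and to check $\mathbf C_1$ for Markov matrices.

\begin{proof}[Proof of Theorem \ref{th:main}]
Fix $t\in\R$, and put
\[
r_n=1+\frac{\gamma_n+t}{\sqrt{4n\gamma_n}},\qquad r_n'=1+\frac{\gamma_n'+t}{\sqrt{4n\gamma_n'}}.
\]
Let $\cC$ be the circle $|z|=r_n$, and let $w\le1/(\ell\sqrt n)$. On $\cC_w$ we have $\sqrt n\,\delta=\sqrt{\gamma_n}+O(\ell^{-1/2})$, so
\[
e^{-n\delta^2/2}\le Ce^{-\gamma_n/2}\le C\ell/\sqrt n.
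\]
The set $\cC_w$ has area $O(w)$, its part with $|\Im z|\le\ell/\sqrt n$ has area $O(w\ell/\sqrt n)$, and $|\cC_w\cap\R|=4w$. Hence $\cC$ is admissible. Theorem \ref{th:GFT} with $F(Y)=\mathbf 1_{\{\rho(Y)\le r_n\}}$ gives
\[
\PP(\rho(X)\le r_n)=\PP(\rho(\Gamma)\le r_n)+O(n^{-\kappa/500}).
\]
The first limit now follows from Theorem \ref{th:gauss}.

For the second limit, let $\cC$ be the boundary of
\[
\Omega=\{z:\ \Re z\le r_n',\ \sqrt n\,\delta(z)\le2\sqrt\ell\}.
\]
It consists of a circular arc and a vertical segment. Within distance $w$ of the arc, $e^{-n\delta^2/2}\le Cn^{-2}$. For $z=x+\ii y$ within distance $w$ of the segment, we have $\sqrt n(x^2-1)=\sqrt{\gamma_n'}+O(\ell^{-1/2})$ and $\delta^2\ge(x^2-1)^2+y^4$. Thus
\[
e^{-n\delta^2/2}\le C\ell^{5/4}n^{-1/4}e^{-ny^4/2}
\]
there, and the integral of this function over $|x-r_n'|\le w$ is $O(\ell^{5/4}w/\sqrt n)$. The contributions near the real axis are bounded as before, so $\cC$ is admissible. By Theorem \ref{th:GFT}, the probabilities that all eigenvalues of $X$, respectively of $\Gamma$, lie in $\Omega$ differ by $o(1)$. By the first limit, the constraint $\sqrt n\,\delta\le2\sqrt\ell$ holds for all eigenvalues of both matrices with probability $1-o(1)$. Hence $\PP(\rho'(X)\le r_n')-\PP(\rho'(\Gamma)\le r_n')\to0$, and we conclude by Theorem \ref{th:gauss}.
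\end{proof}

\begin{proof}[Proof of Theorem \ref{th:local}]
Choose a square $\mathcal D$, with sides of slopes $\pm1$, that contains the support of $f$. Let $\mathcal N(Y)$ be the number of eigenvalues of $Y$ in $z_0+n^{-1/2}\mathcal D$. By Lemma \ref{le:density}, $\E\mathcal N(\Gamma)\le C$.

Given $\varepsilon>0$, cut $\mathcal D$ into finitely many congruent squares, so that $|f-\tilde f|\le\varepsilon$ for a real function $\tilde f$ which is constant inside each small square and vanishes off $\mathcal D$. Let $\cC$ be the image of the boundaries of the small squares under $v\mapsto z_0+n^{-1/2}v$. It consists of a bounded number of segments of length $O(n^{-1/2})$ and slope $\pm1$, all within distance $O(n^{-1/2})$ of $z_0$. So $\cC$ is admissible. Theorem \ref{th:GFT} applies to both
\[
\exp\Big(\ii\sum_j\tilde f\big(\sqrt n(\lambda_j(Y)-z_0)\big)\Big)\qquad\text{and}\qquad\min\{1,\varepsilon\mathcal N(Y)\}.
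\]
Replacing $\tilde f$ by $f$ changes the first function by at most twice the second. Therefore the difference in Theorem \ref{th:local} has modulus at most $4\varepsilon\E\mathcal N(\Gamma)+o(1)$. Since $\varepsilon$ is arbitrary, it tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:markov}]
The matrix $M$ does not change when all the $\xi_{ij}$ are multiplied by a constant, so we may take $\mu=1$. Let $\mathbf 1=(1,\dots,1)^T$, and set
\[
x_{ij}=\frac{nm_{ij}-1}\sigma,\qquad\text{that is,}\qquad X=\frac{\sqrt n}\sigma\Big(M-\frac1n\mathbf 1\mathbf 1^T\Big).
\]
The matrices $M$ and $M-n^{-1}\mathbf 1\mathbf 1^T$ have the eigenvector $\mathbf 1$, with eigenvalues $1$ and $0$, and they induce the same map on $\CC^n/\CC\mathbf 1$. So the eigenvalues of $X$ are $0$ and $\sigma^{-1}\sqrt n\lambda_j(M)$, $j\ge2$. By Theorem \ref{th:main}, it suffices to verify $\mathbf C_1$.

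We drop the row index. Let $\bar\xi=n^{-1}\sum_j\xi_j$ and $\mathbf w=\sigma^{-1}(\xi_j-\bar\xi)_j$, so that $\bx=\mathbf w/\bar\xi$ when $\bar\xi>0$. We always have $\|\bx\|\le n/\sigma$, and $\bar\xi\ge1/2$ with overwhelming probability. Hence the event $\{\bar\xi<1/2\}$ is negligible in all the moment bounds below.

For a unit vector $v$ with coordinate mean $\bar v$, we have $v^T\mathbf w=\sigma^{-1}\sum_j(v_j-\bar v)(\xi_j-1)$. The Marcinkiewicz--Zygmund inequality gives (b).

Next, write $\|\mathbf w\|^2/n=1+a$ and $\bar\xi=1+b$. Then $\E a=-1/n$ and $\E b=0$, and both $a$ and $b$ are $O(n^{-1/2})$ in every $L^p$. On $\{\bar\xi\ge1/2\}$,
\[
\frac{\|\bx\|^2}n=\frac{1+a}{(1+b)^2}=1+a-2b+O(a^2+b^2).
\]
This proves (c), and shows that $\E\|\bx\|^2/n=1+O(1/n)$.

Finally, the coordinates of $\bx$ are exchangeable and add up to zero. Therefore $\E x_j=0$, $\E x_j^2=1+O(1/n)$, and $\E x_jx_k=-\E x_1^2/(n-1)$ for $j\ne k$. This is (a).
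\end{proof}

\begin{remark}\label{re:as}
For completeness we derive the almost sure part of Chafa\"{\i}'s conjecture. Let the $\xi_{ij}$ come from one infinite array of standard exponential variables, and put $W=n^{-1/2}(\xi_{ij}-1)_{n,n}$ and $v=n^{-1/2}\mathbf 1$. Then $X=D^{-1}W(I-vv^T)$, where $D$ is the diagonal matrix of the row means, and $\|D-I\|_{op}\to0$ almost surely. For each fixed $k\ge1$, almost surely $\limsup\|W^k\|_{op}\le k+1$ by \cite{BY}, and $v^TW^kv\to0$ by \cite[Section 2]{Tao}. So in the expansion of $(W(I-vv^T))^k$, the terms with two or more factors $vv^T$ tend to zero, and $\limsup\|X^k\|_{op}\le(k+1)^3$. Taking $k$-th roots and letting $k\to\infty$ gives $\limsup\sqrt n|\lambda_2(M)|\le1$. The matching lower bound follows from the almost sure circular law of \cite{BCC}.
\end{remark}

\section{Appendix A}

This appendix is devoted to Lemma \ref{le:tail}.

\begin{proof}[Proof of Lemma \ref{le:tail}]
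Write $z=x+\ii y$. By symmetry we may assume $y>0$. Put $R=(\Gamma-z)^{-1}$, $u=Re_1$ and $L=Hn^{1/4}$.

\emph{Step 1: reduction to one column.} Let $v$ be uniform on the real unit sphere and independent of $\Gamma$. By orthogonal invariance, $\|Rv\|$ has the law of $\|u\|$. If $v_0$ is a top right singular vector of $R$, then $\|Rv\|\ge\|R\|_{op}|v_0^*v|$. The real or the imaginary part of $v_0$ has norm at least $2^{-1/2}$, so $|v_0^*v|\ge n^{-1/2}$ with conditional probability at least $c$. Hence
\begin{equation}\label{eq:onecol}
\PP(\|R\|_{op}\ge Hn^{3/4})\le C\,\PP(\|u\|\ge L).
\end{equation}

\emph{Step 2: the density of $u$.} For $U=(\Re u,\Im u)\in\R^{n\times2}$, the equation $(\Gamma-z)u=e_1$ reads
\begin{equation}\label{eq:U}
\Gamma U-UZ=(e_1,0),\qquad Z=\begin{pmatrix}x&y\\-y&x\end{pmatrix}.
\end{equation}
Almost surely the solution is unique and has rank two. Indeed, suppose that $u$ is a complex multiple of a real vector $v$. Then $(\Gamma-z)v\in\CC e_1$. The imaginary part shows that $v\in\R e_1$, and the real part then shows that $\Gamma e_1\in\R e_1$, which is a null event.

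We apply Lemma \ref{le:KR} to the field $U\mapsto\Gamma U-UZ$ on the matrices of rank two. Its Jacobian is $|\det(\Gamma-z)|^2$. Thus the density of $U$ is the density of $\Gamma U$ at $UZ+(e_1,0)$, multiplied by the conditional expectation of $|\det(\Gamma-z)|^2$ given \eqref{eq:U}.

Write $U=VTW$, where $V\in\R^{n\times2}$ has orthonormal columns, $T=\diag(t_1,t_2)$ with $t_1>t_2>0$, and $W$ is the rotation by $\phi\in[0,2\pi)$. This parametrization is two to one, and
\[
dU=\tfrac12(t_1t_2)^{n-2}(t_1^2-t_2^2)\,dt_1\,dt_2\,d\phi\,dV.
\]
Here $dV$ is the invariant measure of total mass $|S^{n-1}||S^{n-2}|=2(2\pi)^{n-1}/(n-2)!$. Put
\[
\ba=V^Te_1\in\R^2,\qquad r=(1-\|\ba\|^2)^{1/2},\qquad q=t_1/t_2,\qquad\omega=y(q-q^{-1}).
\]
Under the normalized invariant measure, $\ba$ has the density $\frac{n-2}{2\pi}r^{n-4}$ on the unit disk. Since $W$ commutes with $Z$, the constraint \eqref{eq:U} is equivalent to
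\[
\Gamma V=V\Lambda+e_1\bh^T,\qquad\Lambda=\begin{pmatrix}x&yq\\-y/q&x\end{pmatrix},\qquad\bh=\Big(\frac{\cos\phi}{t_1},\frac{\sin\phi}{t_2}\Big)^T.
\]
The singular values $s_1\ge s_2$ of $\Lambda$ satisfy $s_1s_2=|z|^2$ and $s_1-s_2=\omega$. The density of $\Gamma U$ at the required point is
\[
\Big(\frac n{2\pi}\Big)^n(t_1t_2)^{-n}\exp\Big(-\frac n2\|V\Lambda+e_1\bh^T\|_F^2\Big),
\]
and
\begin{align}
\|V\Lambda+e_1\bh^T\|_F^2&=s_1^2+s_2^2-\|\Lambda^T\ba\|^2+\|\bh+\Lambda^T\ba\|^2\notag\\
&\ge2|z|^2r+(s_1r-s_2)^2+\|\bh+\Lambda^T\ba\|^2.\label{eq:expo}
\end{align}

\emph{Step 3: the determinant.} Complete the columns of $V$ to an orthonormal basis. In this basis, conditionally on \eqref{eq:U},
\[
\Gamma-z=\begin{pmatrix}\Lambda-z&\Gamma_{12}\\0&\Gamma_{22}-z\end{pmatrix}+\begin{pmatrix}\ba\\r\mathbf f\end{pmatrix}(\bh^T,0),
\]
where $\mathbf f\in\R^{n-2}$ is a unit vector and $\Gamma_{12},\Gamma_{22}$ have i.i.d. $N(0,1/n)$ entries. The first matrix on the right is singular. So the formula for the determinant of a rank one perturbation gives
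\[
\det(\Gamma-z)=\mathbf p^T\big(\ba\det(\Gamma_{22}-z)-r\,\Gamma_{12}\adj(\Gamma_{22}-z)\mathbf f\big),
\]
with
\[
\mathbf p^T=\bh^T\adj(\Lambda-z)=y\,(h_2/q-\ii h_1,\ -qh_1-\ii h_2),\qquad\|\mathbf p\|^2=y^2(t_1^{-2}+t_2^{-2}).
\]
The conditional expectation of $|\det(\Gamma-z)|^2$ is therefore at most
\begin{equation}\label{eq:conddet}
\|\mathbf p\|^2\Big(\|\ba\|^2\,\E|\det(\Gamma_{22}-z)|^2+\frac1n\E\|\adj(\Gamma_{22}-z)\mathbf f\|^2\Big).
\end{equation}

Let $\Gamma_m$ be an $m\times m$ matrix with i.i.d. $N(0,1/n)$ entries, and let $D_m=\E|\det(\Gamma_m-z)|^2$. Distinct multilinear monomials in the entries are orthogonal, so
\[
D_m=\sum_{j=0}^mc_{m,j},\qquad c_{m,j}=|z|^{2(m-j)}\frac{m!}{(m-j)!\,n^j}.
\]
Expanding in the last row and column, we also get
\[
D_{m+1}=(|z|^2+n^{-1})D_m+n^{-2}\,\E\|\adj(\Gamma_m-z)\|_F^2.
\]
Take $m=n-2$. By orthogonal invariance and the last two displays,
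\[
\frac1n\E\|\adj(\Gamma_{22}-z)\mathbf f\|^2\le\frac nm\big(D_{m+1}-|z|^2D_m\big)=\frac1m\sum_{j=0}^m(j+1)c_{m,j}.
\]
For $z\in\An$ we have $c_{m,j}\le C|z|^{2n}\exp(2Aj/\sqrt n-j^2/(2n))$. Summing over $j$, we see that \eqref{eq:conddet} is at most
\begin{equation}\label{eq:detbound}
C|z|^{2n}\|\mathbf p\|^2(1+\sqrt n\|\ba\|^2).
\end{equation}

\emph{Step 4: a change of variables.} We pass from $(t_1,t_2,\phi)$ to $(\omega,\bh)$. We have $dt_1dt_2=t_1q^{-2}dt_1dq$, and $d\bh=qt_1^{-3}dt_1d\phi$ for fixed $q$. Hence
\[
\frac{t_1^2-t_2^2}{t_1^2t_2^2}\,\|\mathbf p\|^2\,dt_1\,dt_2\,d\phi=y^2(q-q^{-3})\,dq\,d\bh=\omega\,d\omega\,d\bh.
\]
By Stirling's formula, the normalizing constants in Step 2 multiply to $O(n^{5/2}e^n)$. From $\log r\le-(1-r)-(1-r)^2/2$ and $n\delta^3=o(1)$ we get
\[
e^n|z|^{2n}r^{n-6}e^{-n|z|^2r}\le Ce^{n(\log(1+\delta)-\delta)+n\delta(1-r)-n(1-r)^2/2}\le Ce^{-n(1-r-\delta)^2/2}.
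\]
Combining these facts with \eqref{eq:expo} and \eqref{eq:detbound}, we find that the joint density of $(\omega,\bh,\ba)$ is at most
\begin{equation}\label{eq:joint}
Cn^{5/2}\,r^2\omega\,(1+\sqrt n\|\ba\|^2)\,e^{-nS/2},
\end{equation}
where
\[
S=(1-r-\delta)^2+(s_1r-s_2)^2+\|\bh+\Lambda^T\ba\|^2.
\]
Note that $\Lambda$, $s_1$ and $s_2$ are functions of $\omega$ alone.

\emph{Step 5: integration.} On $\{S>\ell^2/n\}$ we use $e^{-nS/2}\le e^{-\ell^2/4}e^{-nS/4}$ and integrate over $\bh$ first. Since $s_1r-s_2\ge\omega r-2$ and
\[
\int_0^\infty r^2\omega\,e^{-n(\omega r-2)_+^2/4}\,d\omega\le C,
\]
this region has probability at most $Cn^3e^{-\ell^2/4}\le n^{-11}$.

On $\{S\le\ell^2/n\}$ we have $\|\ba\|^2\le2(1-r)\le C\ell/\sqrt n$ and $c\le s_2\le s_1\le C$. It follows that
\[
\omega=(s_1r-s_2)+s_1(1-r)\le C\ell/\sqrt n,\qquad\|\bh\|\le C\ell n^{-1/4}.
\]
For given $(\omega,\bh)$, the vector $\ba$ is confined to an ellipse of area at most $C\ell^2/n$. Moreover, $\|u\|\ge L$ implies $t_1\ge L/\sqrt2$, and so $|h_1|\le\sqrt2/L$. Integrating \eqref{eq:joint} over $\ba$, $\omega$ and $\bh$, we obtain
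\begin{equation}\label{eq:final}
\PP\big(\|u\|\ge L,\ S\le\ell^2/n\big)\le\ell^Cn^{5/2}\cdot\frac1n\cdot\frac1n\cdot\frac1{Ln^{1/4}}\cdot\sup e^{-nS/2}=\frac{\ell^C}H\sup e^{-nS/2},
\end{equation}
where the supremum is taken over the event on the left.

If $y\le\ell/\sqrt n$, the supremum is at most $1\le\Theta(z)$. If $y>\ell/\sqrt n$, then on this event $q\le1+\omega/y\le C$, and hence $\|\bh\|\le C/L$. As $H\ge\ell$, this gives
\[
1-r\le\|\ba\|^2\le C(L^{-2}+\ell^2/n)\le C\ell^{-2}n^{-1/2}.
\]
Thus $n|\delta|(1-r)\le C$, and the supremum is at most $Ce^{-n\delta^2/2}$. In both cases the lemma follows from \eqref{eq:onecol} and \eqref{eq:final}.
\end{proof}

\section{Appendix B}

Here we supply the proof of Lemma \ref{le:rot}.

\begin{proof}[Proof of Lemma \ref{le:rot}]
Write $\bx=\bx_i$, let $\bg\sim N(0,I_n)$, and denote the integral in the lemma by $\Delta(O)$. Split each $v_a$ into its real and imaginary parts, and split these into the parts supported on $J$ and on $J^c$. The part supported on $J$ has norm at most $n^{-1/4}\|v_a\|_J$. By multilinearity, it is enough to consider real unit vectors, of which $v_1,\dots,v_j$ are supported on $J$ and the others on $J^c$, and to prove
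\begin{equation}\label{eq:goal}
\|\Delta(O)\|_{L^p}\le C_p\,n^{(s+j-4)/4-\kappa}.
\end{equation}
By (b) and H\"older's inequality, $|\Delta(O)|\le C$, and $\Delta$ is $C$-Lipschitz for the Frobenius norm. Since $\kappa\le1/4$, the first fact proves \eqref{eq:goal} when $s+j\ge5$.

\emph{The cases $(s,j)=(3,0),(3,1),(4,0)$.} By Lemma \ref{le:SO},
\[
\|\Delta-\E_O\Delta\|_{L^p}\le C_pn^{-1/2}\le C_pn^{-1/4-\kappa},
\]
so only the mean has to be estimated. A prime will denote the projection onto the coordinates in $J^c$. For fixed $\by$, the vector $O^T\by'$ has the law of $\|\by'\|\vartheta$, where $\vartheta$ is uniform on the unit sphere of $\R^{J^c}$. By (b) and (c),
\begin{equation}\label{eq:shell}
\big\|\,\|\bx'\|^2/n-1\big\|_{L^2}\le Cn^{-\kappa},
\end{equation}
and the same holds for $\bg'$.

For $(3,0)$ the mean is zero, because $\vartheta$ is symmetric. For $(3,1)$ the Gaussian part of the mean is zero. Using $\E v_1^T\bx=0$ and \eqref{eq:shell}, we get
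\[
|\E_O\Delta|=\frac{|v_2^Tv_3|}{n-4}\,\Big|\E\big[(v_1^T\bx)(\|\bx'\|^2-n)\big]\Big|\le Cn^{-\kappa}.
\]
For $(4,0)$, again by \eqref{eq:shell},
\[
|\E_O\Delta|=\Big|\E\prod_{a=1}^4v_a^T\vartheta\Big|\cdot\big|\E\|\bx'\|^4-\E\|\bg'\|^4\big|\le Cn^{-2}\cdot n^{2-\kappa}.
\]
This gives \eqref{eq:goal} in all three cases.

\emph{The case $s=2$.} Now $\Delta(O)=(Ov_1)^TE\,Ov_2$ with $E=\E\bx\bx^T-I$. By (a), the entries of $E$ are $O(1/n)$. If $j=2$, then $|\Delta|\le C/n$. If $j=1$, then $|\Delta|\le\|Ev_1\|\le Cn^{-1/2}$. If $j=0$, polarization reduces the problem to bounding $\vartheta^TE\vartheta$. Realize $\vartheta$ as $\bg'/\|\bg'\|$, which is independent of $\|\bg'\|$. The standard moment bound for Gaussian quadratic forms gives
\[
(n-4)\|\vartheta^TE\vartheta\|_{L^p}\le\|\bg'^TE\bg'\|_{L^p}\le\sum_k|E_{kk}|+C_p\|E\|_F\le C_p,
\]
so $\|\Delta\|_{L^p}\le C_p/n$. Each of these three bounds implies \eqref{eq:goal}, and the proof is complete.
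\end{proof}

\end{document}
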